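\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb}

\def\FF{{\cal F}}
\def\TT{{\cal T}}
\def\PP{{\cal P}}
\def\eps{\epsilon}
\def\empt{\emptyset}
\def\sem{\setminus}
\def\subs{\subseteq}
\def\opt{{\sf opt}}
\def\Drop{{\sf Drop}}
\def\gain{{\sf gain}}
\def\TCA{{\sc $1$-CA}}
\def\CFC{{\sc CFC}}
\def\TCDS{{\sc $2$-CDS}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:\/}}{\hfill $\Box$\vskip 0.1in}

\begin{document}
\begin{frontmatter}

\title{Weighted $2$-node-connectivity augmentation\\ and $2$-connected domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve the approximation ratios of two $2$-connectivity problems.
\begin{itemize}
\item
{\sc $1$-Connectivity Augmentation} asks for a cheapest set of permitted edges that makes a connected graph $2$-connected.
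We obtain ratio $1.5+\eps$ for arbitrary costs, and the same ratio for covering any symmetric crossing family.
The best previous ratios were $2$ for arbitrary costs and $1.8596$ for unit costs.
\item
{\sc $2$-Connected Dominating Set} asks for a dominating $2$-connected subgraph with the fewest nodes.
We obtain ratio $(1+o(1))\ln\Delta$, where $\Delta$ is the maximum degree.
The leading constant is optimal unless P$=$NP. The previous ratio was $O(\log^4 n)$.
\end{itemize}
The first result uses the local search of Traub and Zenklusen, with a new decomposition of an optimal solution along shortest paths.
\end{abstract}

\begin{keyword}
$2$-connectivity, symmetric crossing family, local search, dominating set, approximation algorithm
\end{keyword}
\end{frontmatter}

\section{Introduction} \label{s:intro}

We study the two main problems of Nutov \cite{N}. In the first one we allow arbitrary non-negative costs.

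\begin{center} \fbox{\begin{minipage}{0.96\textwidth}
\underline{\sc $1$-Connectivity Augmentation} ({\TCA}) \\
{\em Input:} A connected graph $G$ and a set $E$ of permitted edges with costs. \\
{\em Output:} A cheapest $J \subs E$ for which $G \cup J$ is $2$-connected.
\end{minipage}} \end{center}

Let $\FF$ be a family of non-empty proper subsets of a groundset.
It is {\bf symmetric} if it is closed under complements.
It is {\bf crossing} if it contains $A \cap B$ and $A \cup B$ for all $A,B \in \FF$ that intersect and whose union is not the groundset.
An edge {\bf covers} a set if exactly one of its ends is in the set.
By \cite{N}, {\TCA} is a special case of the next problem.

\begin{center} \fbox{\begin{minipage}{0.96\textwidth}
\underline{\sc Crossing Family Cover} ({\CFC}) \\
{\em Input:} A symmetric crossing family $\FF$ and a set $E$ of edges with costs. \\
{\em Output:} A cheapest $J \subs E$ that covers every member of $\FF$.
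\end{minipage}} \end{center}

We assume that $\FF$ is given by its linear size representation \cite{DN,FJ}, which is one of the two input models of \cite{N}.
The representation is recalled in Section~\ref{s:red}.

Ratio $2$ for {\TCA} is due to Frederickson and J\'aJ\'a \cite{FJa}, and to our knowledge it was not improved for arbitrary costs.
For unit costs, Nutov \cite{N} obtained ratio $1.91$ for both problems by a reduction to the Steiner tree instances of \cite{BGA}.
The ratio for these instances was then lowered to $1.892$ \cite{ADS} and to $1.8596$ \cite{HJS}.

\begin{theorem} \label{t:1}
For any fixed $\eps>0$, {\CFC} with arbitrary costs admits a deterministic polynomial time algorithm with ratio $1.5+\eps$.
\end{theorem}

\begin{corollary} \label{c:1}
{\TCA} with arbitrary costs admits ratio $1.5+\eps$.
\end{corollary}

Traub and Zenklusen \cite{TZ} proved this ratio when $\FF$ is the family of minimum edge-cuts of a graph, and it is still the best one known for that case.
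Their theorem does not apply to {\TCA}. The reason is that a cut-node with $d$ sides has $2^{d-1}-1$ bipartitions to be covered, and these are not represented by a cactus when $d \geq 4$.

The second problem is the following.

\begin{center} \fbox{\begin{minipage}{0.96\textwidth}
\underline{\sc $2$-Connected Dominating Set} ({\TCDS}) \\
{\em Input:} A simple graph $G=(V,E)$ with $n$ nodes and maximum degree $\Delta$. \\
{\em Output:} A smallest dominating set $S \subs V$ for which $G[S]$ is $2$-connected.
\end{minipage}} \end{center}

The algorithm of \cite{N} has expected ratio $O(\sigma\log^3 n)$, where $\sigma$ is the stretch of a probabilistic spanning tree embedding.
With the recent bound $\sigma=O(\log n)$ \cite{Haj}, this is $O(\log^4 n)$.

\begin{theorem} \label{t:2}
{\TCDS} admits a deterministic polynomial time algorithm with ratio $L+O(\sqrt{L\log L})$, where $L=\ln(\Delta+1)$.
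Unless {\em P$=$NP}, it does not admit ratio $(1-\eps)\ln n$ for any fixed $\eps>0$.
\end{theorem}

\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|c|c|} \hline
{\bf problem} & {\bf previous} & {\bf this paper} \\ \hline
{\TCA} and {\CFC}, unit costs & $1.8596$ \cite{N,HJS} & $1.5+\eps$ \\ \hline
{\TCA} and {\CFC}, arbitrary costs & $2$ \cite{FJa,N-L} & $1.5+\eps$ \\ \hline
{\TCDS} & $O(\log^4 n)$ \cite{N,Haj} & $(1+o(1))\ln\Delta$ \\ \hline
\end{tabular}
\caption{Approximation ratios for the problems considered.}
\end{center}
\end{table}

The outer layer of the proof of Theorem~\ref{t:1} is taken from Traub and Zenklusen \cite{TZ-L,TZ}.
This includes the directed solution whose arcs are responsible for cuts, the potential function, and the search for an improving set of small width by dynamic programming.
The adjacency relation on edges comes from \cite{BFGM,N}. Two ingredients are new.
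\begin{itemize}
\item
We split an optimal solution by repeatedly removing a shortest path in its adjacency graph.
This replaces the festoon decomposition of \cite{TZ}, and it works for every symmetric crossing family.
Recursive removal of shortest paths is a known tool for minor-free graphs, cf.\ \cite{AGG}.
We cut the resulting tree by the usual shifting argument.
\item
Such a path may contain arbitrarily many edges that pass through one cut-node.
We bypass most of them by artificial edges priced by bottleneck distance.
These edges do not change the optimum, and the ones we use cost a small fraction of it.
\end{itemize}
Theorem~\ref{t:2} rests on the observation that a node whose closed neighborhood is inclusion maximal can be attached to an optimal solution by a path of at most three edges.

Better ratios are known in some special cases of {\CFC}.
Edge-connectivity augmentation with unit costs admits ratio $1.393$ \cite{CTZ}.
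For {\sc Tree Augmentation}, a ratio below $1.5$ for arbitrary costs appears in \cite{CDKS}, and ratio $4/3$ for unit costs is announced in \cite{Kor}.
For {\TCA} and {\CFC} with unit costs, ratio $5/3$ was known when all permitted edges join leaves \cite{N-L}.

Sections \ref{s:red}--\ref{s:dp} prove Theorem~\ref{t:1}, and Section~\ref{s:cds} proves Theorem~\ref{t:2}.

\section{Reducing {\CFC} to a hypercactus with shortcuts} \label{s:red}

A {\bf hypercactus} is a node set $V$ with a collection of subsets of size at least $2$, called {\bf cells}, such that the node-cell incidence graph $\TT$ is a tree.
Each cell is declared to be a {\bf clique} or a {\bf ring}, and each ring has a cyclic order.
For a node $x$ of a cell $B$, the {\bf branch} of $x$ at $B$ is the set of nodes in the component of $\TT \sem \{B\}$ that contains $x$.
A {\bf cut} of $B$ is the union of the branches of a non-empty proper subset of $B$; if $B$ is a ring, this subset must be an interval.
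The cuts of all cells form a symmetric crossing family. The converse is due to Dinitz and Nutov, and to Fleiner and Jord\'an.

\begin{theorem}[\cite{DN,FJ}] \label{t:rep}
For any symmetric crossing family $\FF$ on a set $U$ there are a hypercactus of size $O(|U|)$ and a map $\varphi$ from $U$ to its nodes such that
$\FF=\{\varphi^{-1}(A): A \mbox{ is a cut}\}$.
\end{theorem}

For {\TCA}, the tree $\TT$ is the block-tree of $G$. The nodes are the blocks, and the blocks that contain a given cut-node form a clique.
The reduction of \cite[Section~2]{N} replaces each permitted edge by an edge between two blocks, so it preserves costs.
Hence Corollary~\ref{c:1} follows from Theorem~\ref{t:1}.

From now on $E$ is a set of edges on the nodes of a hypercactus, and we call them {\bf links}.
Loops are deleted, the costs $c$ are integers, and the instance is feasible.
A link {\bf touches} the nodes and {\bf uses} the cells that lie on the path in $\TT$ between its ends.
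If it uses $B$, then it touches exactly two nodes of $B$, and this pair is its {\bf trace} in $B$.
A link covers a cut of $B$ if and only if it uses $B$ and its trace covers the cut.
In particular, a link set covers all cuts of a clique $B$ if and only if its traces form a connected spanning graph on $B$.

We modify the instance in two steps.

First, we arrange that {\em every node is in at most two cells}.
If $x$ lies in cells $B_1,\ldots,B_p$ with $p \geq 3$, replace it by $x_i$ in $B_i$, and move the ends of links from $x$ to $x_1$.
Add a ring $x_1,\ldots,x_p$ with zero cost links between consecutive nodes.
These links cover the cuts of the new ring and no others, and the traces in the old cells are unchanged.
So the new instance is equivalent. The links present at this point are called {\bf regular}.

Second, for every clique $B$ and distinct $x,y \in B$ we add a link $xy$, called a {\bf shortcut}.
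Its cost is the least $\mu$ such that $x$ and $y$ are connected by the traces in $B$ of regular links of cost at most $\mu$.

\begin{lemma} \label{l:short}
Any feasible solution can be converted in polynomial time into one that has only regular links and costs no more.
\end{lemma}
\begin{proof}
Delete a shortcut $xy$ of a clique $B$. It uses no other cell.
If the traces in $B$ become disconnected, then they form two components, one containing $x$ and the other containing $y$.
Some regular link of cost at most $c(xy)$ has a trace that joins them. Add this link and repeat.
\end{proof}

Two links are {\bf adjacent} if they touch a common node, or if their traces in some ring {\bf cross}, that is, consist of four nodes that alternate around the ring.
A link set $K$ is {\bf connected} if it is connected under adjacency. We write $V(K)$ for the set of nodes touched by $K$.
The following facts about a cell $B$ are immediate, since every other cell lies inside one branch at $B$.
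\begin{itemize}
\item[(B1)]
A link that does not use $B$ touches just one branch at $B$. A link with trace $xy$ in $B$ touches just the branches of $x$ and $y$.
\item[(B2)]
Two adjacent links touch a common branch at $B$, unless $B$ is a ring in which their traces cross.
\end{itemize}

\begin{lemma} \label{l:con}
{\em (i)} A connected link set $K$ covers every cut that contains some but not all nodes of $V(K)$.
{\em (ii)} A feasible solution $J$ is connected, and $V(J)=V$.
\end{lemma}
\begin{proof}
(i) Suppose that $K$ does not cover a cut $A$. By (B1), each link of $K$ touches nodes on one side of $A$ only.
By (B2), links on opposite sides are not adjacent. So $V(K)$ lies on one side.

(ii) Let $B$ be a cell. Each branch at $B$ is a cut, so each node of $B$ is in a trace of $J$.
Group these traces into components, where two traces are joined if they meet or cross.
The components partition $B$ into classes. Suppose that there are at least two classes.
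If $B$ is a clique, any class gives an uncovered cut.
If $B$ is a ring, draw the traces as chords of a disc. The components are disjoint connected sets, so no two classes interleave.
Hence some class is an interval, and it gives an uncovered cut.
Thus the links of $J$ that use $B$ are connected and touch all of $B$. As $\TT$ is connected, (ii) follows.
\end{proof}

\section{The local search (Theorem~\ref{t:1})} \label{s:ls}

Let $n=|V|$, let $\opt$ be the optimal cost, and fix a root $r \in V$.
Let $H$ be the graph on $V \cup E$ in which each link is joined to the links adjacent to it and to the nodes it touches.
The {\bf skeleton} is the graph on $V$ that has a cycle through each cell, or a single edge if the cell has two nodes.
In a ring the cycle follows the cyclic order, and in a clique it is arbitrary.
The skeleton is connected and has maximum degree at most $4$.
For $K \subs E$ let $G_K$ be the union of $H[V \cup K]$ and the skeleton. The {\bf width} of $K$ is the treewidth of $G_K$.

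Suppose that we have a linear order $\prec$ on $V$ that starts with $r$, and weights $w \geq 0$ on $V$ with $w(r)=0$.
For a connected link set $K$, let $\Drop(K)$ be $V(K)$ without its first node, and let
$$
\gain(K)=w(\Drop(K))-1.5\,c(K).
$$
We regard the empty set as connected, with gain $0$. The next two lemmas are proved in Sections \ref{s:dec} and \ref{s:dp}.

\begin{lemma} \label{l:dec}
For every integer $q \geq 2$ there is $t=t(q)$ with the following property.
For any $\prec$ and $w$ there are connected link sets $K_1,\ldots,K_p$, $p \leq n$, each of width at most $t$, such that
$$
\sum_i c(K_i) \leq (1+4/q)\,\opt \qquad \mbox{and} \qquad \sum_i w(\Drop(K_i)) \geq (1-1/q)\,w(V).
$$
\end{lemma}

\begin{lemma} \label{l:dp}
For fixed $t$, one can find in polynomial time a connected link set whose gain is at least that of every connected link set of width at most $t$.
\end{lemma}

An {\bf arc} is an orientation of a link. An arc set $D$ is a {\bf directed cover} if every cut that avoids $r$ is entered by an arc of $D$.
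The links underlying $D$ then form a feasible solution, whose cost we denote by $c(D)$.
The potential $\Phi(D)$ counts $c(\ell)$ for each link $\ell$ with one arc in $D$, and $1.5\,c(\ell)$ for each link with both arcs in $D$.

\begin{lemma} \label{l:order}
Given a directed cover, one can find in polynomial time a subset $D$ of it and an order $\prec$ starting with $r$, with the following properties.
The arcs of $D$ have distinct heads, different from $r$.
Every cut $A$ that avoids $r$ is entered by an arc of $D$ whose head is the first node of $A$.
\end{lemma}
\begin{proof}
Start with the list $(r)$. While some cut avoids the list, choose an inclusion maximal such cut $C$ and an arc that enters it.
Put this arc in $D$ and append its head to the list. At the end, append the remaining nodes in any order.

Let $A$ be a cut that avoids $r$. Its first node $y$ was appended inside the loop, for some cut $C$, and at that time $A$ avoided the list.
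As $y \in A \cap C$ and $r \notin A \cup C$, the set $A \cup C$ is a cut.
So $A \subs C$ by maximality, and the arc chosen for $C$ enters $A$.
\end{proof}

Let $q=2+\lceil 9/\eps \rceil$. The algorithm starts with both arcs of every link, and repeats the following steps.
\begin{enumerate}
\item
Apply Lemma~\ref{l:order} to obtain $D$ and $\prec$.
\item
If $v$ is the head of an arc of $D$ with underlying link $\ell$, set $w(v)=c(\ell)/2$ if both arcs of $\ell$ are in $D$, and $w(v)=c(\ell)$ if not.
All other nodes get weight $0$. Note that $w(V)=c(D)$.
\item
Find $K$ by Lemma~\ref{l:dp} with $t=t(q)$. If $\gain(K) \leq c(D)/(qn)$, stop and return the links underlying $D$.
\item
Delete the arcs of $D$ whose heads are in $\Drop(K)$, and then add both arcs of every link in $K$.
\end{enumerate}

Step 4 yields a directed cover. Indeed, let $A$ be a cut that avoids $r$, with first node $y$.
If $y \notin \Drop(K)$, the arc with head $y$ is kept.
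Otherwise, the first node of $V(K)$ precedes $y$ and so is not in $A$. Then $K$ covers $A$ by Lemma~\ref{l:con}(i).

Step 1 does not increase $\Phi$.
In step 4 the deletions decrease $\Phi$ by at least $w(\Drop(K))$, and the additions increase it by at most $1.5\,c(K)$.
So every full iteration decreases $\Phi$ by more than $c(D)/(qn) \geq 2\Phi(D)/(3qn)$.
Since $2\Phi$ is an integer, the number of iterations is polynomial.

When the algorithm stops, each of the at most $n$ sets in Lemma~\ref{l:dec} has gain at most $c(D)/(qn)$. Summing, we get
$$
(1-1/q)\,c(D)-1.5\,(1+4/q)\,\opt \leq c(D)/q .
$$
Hence $c(D) \leq 1.5\,\frac{q+4}{q-2}\,\opt \leq (1.5+\eps)\,\opt$.
Lemma~\ref{l:short} removes the shortcuts, and Theorem~\ref{t:1} follows.

\section{Decomposing an optimal solution (Lemma~\ref{l:dec})} \label{s:dec}

Let $J$ be an optimal solution that has only regular links, and put $R=2^q$.
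For $s \in \{0,\ldots,q-1\}$, let $\theta(\ell)$ be the largest number of the form $2^sR^i$, $i \in \mathbb{Z}$, that is at most $c(\ell)$; if $c(\ell)=0$ let $\theta(\ell)=0$.
The average of $\theta(\ell)$ over $s$ is at most $c(\ell)(1+\frac12+\frac14+\cdots)/q$. So we can fix $s$ such that
\begin{equation} \label{e:theta}
\theta(J) \leq 2\,\opt/q .
\end{equation}

\subsection{Shortening a path}

\begin{lemma} \label{l:path}
Let $P=(\ell_1,\ldots,\ell_m)$ be an induced path in $H$ that consists of regular links.
There is a connected set $Q$, which consists of shortcuts and of some links of $P$ including $\ell_1$ and $\ell_m$, such that:
\begin{itemize}
\item[{\em (a)}] $V(Q) \subs V(P)$, and each node is touched by at most $6$ links of $Q$.
\item[{\em (b)}] Each clique is used by at most $2R+5$ links of $Q$.
\item[{\em (c)}] The shortcuts in $Q$ have total cost at most $2\,\theta(Q \cap P)$.
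\end{itemize}
\end{lemma}
\begin{proof}
As $P$ is induced, a node is touched by at most two links of $P$, and if there are two then they are consecutive.

Let $B$ be a clique. We claim that the links of $P$ that use $B$ are consecutive.
Suppose that $\ell_i$ and $\ell_j$ use $B$, where $j>i+1$, and the links between them do not.
By (B1) and (B2), the links between them lie in the branch of one node $x \in B$, and both $\ell_i$ and $\ell_j$ touch this branch.
Then both touch $x$, a contradiction.
Again by (B1) and (B2), consecutive links that use $B$ have a common node in their traces.
So if at least three links use $B$, their traces form a simple path in $B$.

The {\bf run} of $B$ consists of the links of $P$ that use $B$, except for the first two and the last two.
A link that uses both $B$ and another cell $B'$ touches the node of $B$ whose branch contains $B'$. So at most two links of $P$ use both.
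It follows that the runs of distinct cliques are disjoint, and that the links just before and just after a run are in no run.
We may therefore treat each non-empty run separately.

Let $\theta$ be the largest value of $\theta(\ell)$ in the run, and call the links of the run that attain it {\bf heavy}.
Heavy links cost at most $R\theta$, and the other links of the run cost less than $\theta$.
Keep the first $R$ heavy links, or all of them if there are fewer, and let $h \geq 1$ be the number kept.
The remaining links of the run form at most $h+1$ maximal segments.
Replace each segment by the shortcut that joins the two ends of the path formed by its traces.
This shortcut costs no more than the most expensive link in the segment.

The segments before the last kept link contain no heavy link, so their shortcuts cost at most $h\theta$ in total.
The segment after it gives a shortcut of cost at most $\theta$ if $h<R$, and at most $R\theta=h\theta$ if $h=R$.
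The total is at most $2h\theta$, which proves (c).

The resulting set $Q$ is connected, and at most $4+R+(R+1)$ of its links use $B$.
Finally, a node is touched by at most two links of $P$, and by at most two shortcuts in each of the at most two cells that contain it.
\end{proof}

\subsection{The tree of pieces}

We build a rooted tree of connected link sets, called {\bf pieces}, by a recursive procedure.
A call receives a connected set $Z \subs J$, its {\bf region}.
Except in the first call, it also receives a parent piece that has a link adjacent to a link of $Z$.
The first call has $Z=J$, which is connected by Lemma~\ref{l:con}(ii).
A node of $V(Z)$ is {\bf new} for the call if no piece built by an ancestor call touches it.
If there is no new node, the call does nothing. Otherwise it proceeds as follows.
\begin{enumerate}
\item
Let $v$ be the first new node in the order $\prec$.
\item
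Let $P$ be a shortest path in $H[Z]$ from a link that touches $v$ to a link that is adjacent to a link of the parent piece.
In the first call $v=r$, and $P$ is a single link that touches $r$.
\item
Build a piece $Q$ from $P$ by Lemma~\ref{l:path}, and set $v_Q=v$.
\item
Make a call for every connected component of $Z \sem Q$, with parent $Q$.
\end{enumerate}
The calls in step 4 are legal, since $Z$ is connected and $Z \cap Q \neq \empt$.
Each piece touches its node $v_Q$ and is adjacent to its parent. Each regular link lies in at most one piece.
Two pieces are {\bf comparable} if one is an ancestor of the other, where a piece counts as its own ancestor.

\begin{lemma} \label{l:tree}
The pieces have the following properties.
\begin{itemize}
\item[{\em (i)}] Pieces that contain adjacent links, or touch a common node, are comparable.
\item[{\em (ii)}] A regular link of a piece is adjacent to at most three regular links in each ancestor of this piece.
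\item[{\em (iii)}] Every node $u$ is touched by some piece. The highest such piece $Q$, the {\bf owner} of $u$, satisfies $v_Q \preceq u$.
\item[{\em (iv)}] The owner of $v_Q$ is $Q$, and $v_Q \prec v_{Q'}$ for every child $Q'$ of $Q$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The regions $Z,Z'$ of incomparable pieces lie in distinct components created in some step 4.
So no link of $Z$ is adjacent to a link of $Z'$, and $V(Z) \cap V(Z')=\empt$.
It remains to note that a piece touches only nodes touched by its region, and that shortcuts use no ring.

(ii) The link is in the region $Z$ of the ancestor, whose regular links lie on a shortest path in $H[Z]$.
A vertex of a graph has at most three neighbors on a shortest path.

(iii) We have $u \in V(J)$. If $u$ is new for a call and the piece built there does not touch it, then $u$ is new for one of the calls made in step 4.
Regions shrink, so some piece touches $u$. By (i) there is a unique highest one, $Q$.
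The node $u$ is new for the call of $Q$, so $v_Q \preceq u$.

(iv) No proper ancestor of $Q$ touches $v_Q$.
The node $v_{Q'}$ is new also for the call of $Q$, and it differs from $v_Q$ because $Q$ does not touch it.
\end{proof}

By (iv) the nodes $v_Q$ are distinct, so there are at most $n$ pieces.
Choose a residue modulo $q$ such that the pieces $Q$ whose depth has this residue satisfy $\sum w(v_Q) \leq w(V)/q$.
Disconnect these pieces from their parents. The tree splits into subtrees, each with at most $q$ levels.
Let $K_i$ be the union of the pieces in the $i$th subtree. It is connected.
By Lemma~\ref{l:path}(c) and (\ref{e:theta}),
$$
\sum_i c(K_i) \leq c(J)+2\,\theta(J) \leq (1+4/q)\,\opt .
$$
Let $Q_i$ be the top piece of $K_i$.
By (iii) and (iv), every node owned by a piece of $K_i$, other than $v_{Q_i}$, comes after $v_{Q_i}$. So it belongs to $\Drop(K_i)$.
Each $Q_i$ either has the chosen residue or is the root piece, for which $w(v_{Q_i})=w(r)=0$.
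Hence $\sum_i w(\Drop(K_i)) \geq (1-1/q)\,w(V)$.

\subsection{Bounding the width}

Fix $K=K_i$ and number the levels of its subtree $1,\ldots,q$ from the top.
For $x \in V$, let $C_x$ consist of $x$ and the links of $K$ that touch $x$. This is a complete subgraph of $G_K$.
By Lemmas \ref{l:tree}(i) and \ref{l:path}(a), it contains at most $6q$ links.

For a cell $B$, let $G_B$ be the subgraph of $G_K$ induced by $\bigcup_{x \in B}C_x$. Every edge of $G_K$ lies in some $G_B$.
Take a tree decomposition of each $G_B$; for each $x \in B$ it has a bag that contains $C_x$.
For every node $x$ that is in two cells, join two such bags, one from each cell.
The result is a tree decomposition of $G_K$, since the nodes touched by a link are the nodes of a path in $\TT$.
So it suffices to bound the treewidth of each $G_B$ in terms of $q$.
By (B1) and (B2), two links in $G_B$ are adjacent only if they touch a common node of $B$ or their traces cross in $B$.

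\medskip
\noindent{\bf Cliques.}
Let $B$ be a clique and let $a=2R+5$. Consider the multigraph formed by the traces in $B$ of the links of the pieces of $K$.
It is connected, by Lemma~\ref{l:con}(i), and each piece contributes at most $a$ edges to it.

We show by induction on $j$ that a connected subgraph whose edges come from at most $j$ levels has at most $(3a)^j$ edges.
Edges with a common end come from comparable pieces.
So a highest piece that contributes to the subgraph is an ancestor of all the other contributing pieces, and it is the only one on its level.
Deleting its at most $a$ edges leaves at most $2a$ components, each with edges from at most $j-1$ levels.
The subgraph thus has at most $a+2a(3a)^{j-1} \leq (3a)^j$ edges.

Hence at most $(3a)^q$ links of $K$ use $B$.
Deleting them from $G_B$ leaves the skeleton of $B$, with a complete graph on at most $6q+1$ vertices attached at each node.
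So the treewidth of $G_B$ is at most $(3a)^q+6q$.

\medskip
\noindent{\bf Rings.}
Let $B$ be a ring. Only regular links use it.
Place its nodes on a circle in their cyclic order and draw each distinct trace as a chord, such that no three chords share an interior point.
Give each chord the level of one of the links that have this trace.
By Lemma~\ref{l:tree}(i,ii), a chord of level $j$ crosses at most $3q$ chords of level at most $j$.

Let $\Gamma$ be the plane graph formed by the circle and the chords, whose vertices are the nodes of $B$ and the crossing points.
Add to $\Gamma$ an apex outside the circle, joined to all nodes of $B$.
From any crossing point, walk along a chord in one direction.
Within $3q+1$ steps we reach either a node of $B$ or a crossing with a chord of a larger level. In the latter case we continue along that chord.
Thus every vertex is within distance $\rho=q(3q+1)+1$ of the apex.
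A planar graph of radius $\rho$ has treewidth at most $3\rho+1$ \cite{RS}.

In a tree decomposition of $\Gamma$ of this width, delete the apex and replace each $x \in B$ by $C_x$.
Replace each crossing point by the at most $12q$ links whose trace is one of its two chords.
Since every chord is a path in $\Gamma$, this gives a tree decomposition of $G_B$. Its bags have size at most $12q(3\rho+2)$.

\medskip

The proof of Lemma~\ref{l:dec} is complete.

\section{Finding a set of large gain (Lemma~\ref{l:dp})} \label{s:dp}

We try every node $z$ as the first node of $V(K)$. Let $p(v)=w(v)$ if $z \prec v$, and $p(v)=0$ otherwise.
Let $c'=1.5\,c$ on links and $c'=0$ on nodes. A {\bf state} is a triple $(W,S,\PP)$, where:
\begin{itemize}
\item $W \subs V$, and at most $4(t+2)$ skeleton edges leave $W$;
\item $z \in S \subs V \cup E$ and $|S| \leq t+2$;
\item $\PP$ is a partition of $S$.
\end{itemize}
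The skeleton is connected, so $W$ is determined up to complementation by the edges that leave it.
The states can therefore be listed in polynomial time.

A set $X$ with $S \subs X \subs V \cup E$ {\bf realizes} the state if every component of $H[X]$ meets $S$, and every class of $\PP$ lies within one component.
Its {\bf value} for this state is $p(X \cap W)-c'(X \sem S)$.

The algorithm stores at most one realizing set per state. Initially it stores only $\{z\}$, for the state $(\empt,\{z\},\{\{z\}\})$.
In each round it considers every state $(W,S,\PP)$ and every pair $X_1,X_2$ of sets stored at the start of the round, possibly equal.
If $X_1 \cup X_2 \cup S$ realizes the state, it is stored for this state, unless a set of at least the same value is already stored.
After $O(|V|+|E|)$ rounds, let $X$ be the set stored for the {\bf final state} $(V,\{z\},\{\{z\}\})$.
The graph $H[X]$ is connected and contains $z$. So the link set $X \cap E$ is connected, and its gain is at least the value of $X$.
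We return the best such link set over all $z$.

Let $K \neq \empt$ be connected and of width at most $t$, let $z$ be the first node of $V(K)$, and put $Y=K \cup V(K)$.
Then $Y$ realizes the final state with value $\gain(K)$. We show that the algorithm reaches this value.

Take a rooted tree decomposition of $G_K$ with $O(|V|+|E|)$ bags $\beta_i$, each of size at most $t+2$ and containing $z$.
We may assume that every non-leaf has two children, and that the root and the leaves have the bag $\{z\}$.
For a vertex $i$ of this tree, define:
\begin{itemize}
\item $Y_i$, the set of elements of $Y$ that occur in a bag of the subtree of $i$;
\item $W_i$, the set of nodes of $V$ whose highest bag is in the subtree of $i$;
\item $S_i=Y \cap \beta_i$, and the partition $\PP_i$ of $S_i$ by the components of $H[Y_i]$.
\end{itemize}
Every skeleton edge that leaves $W_i$ has an end in $\beta_i$, so $\sigma_i=(W_i,S_i,\PP_i)$ is a state.
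The set $Y_i$ realizes it, because $H[Y]$ is connected, $z \in S_i$, and $S_i$ separates $Y_i \sem S_i$ from $Y \sem Y_i$.

We claim that if $i$ has height $h$, then after $h$ rounds the set stored for $\sigma_i$ has value at least that of $Y_i$.
This holds for the leaves. Let $i$ have children $1$ and $2$, let $X_1,X_2$ be the sets stored for $\sigma_1,\sigma_2$, and put $X=X_1 \cup X_2 \cup S_i$.

Consider a path in $H[Y_i]$ between two elements of $S_1 \cup S_2 \cup S_i$, and split it at all elements of this set.
Each part is either a single edge, which is present in $H[X]$, or a path in $H[Y_j]$ with both ends in $S_j$, for $j=1$ or $j=2$.
In the latter case its ends are in one class of $\PP_j$, so they are connected in $H[X_j]$.
Thus the ends of the whole path are connected in $H[X]$.
Since every component of $H[X_j]$ meets $S_j$, it follows that $X$ realizes $\sigma_i$.

The sets $W_1,W_2$ are disjoint subsets of $W_i$. So the value of $X$ is at least the sum of the values of $X_1$ and $X_2$, plus
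$$
p\big((S_i \cap W_i) \sem (W_1 \cup W_2)\big)-c'\big((S_1 \cup S_2) \sem S_i\big).
$$
For $Y_i,Y_1,Y_2$ the same relation holds with equality, by the definition of a tree decomposition.
This proves the claim, and at the root it gives Lemma~\ref{l:dp}.

\section{Reducing {\TCDS} to multiple domination (Theorem~\ref{t:2})} \label{s:cds}

In this section $G=(V,E)$ is a feasible {\TCDS} instance, $S^*$ is an optimal solution, and $\opt=|S^*|$.
Let $N[v]$ denote the closed neighborhood of $v$. Call $v$ {\bf maximal} if there is no node $u$ with $N[v] \subsetneq N[u]$.
Note that every closed neighborhood is contained in that of a maximal node.

\begin{lemma} \label{l:max}
Given a non-empty set $T$ of maximal nodes, one can find in polynomial time a $2$-connected subgraph that contains $T$ and has at most $4\,\opt+6|T|$ nodes.
\end{lemma}
\begin{proof}
We claim that each $v \in T \sem S^*$ lies on a path of at most three edges between two distinct nodes of $S^*$.
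This is clear if $v$ has two neighbors in $S^*$, so let $x$ be its only neighbor there.
Since $x$ has a neighbor in $S^*$, we have $N[v] \neq N[x]$. As $v$ is maximal, there is $u \in N[v] \sem N[x]$.
Then $u \neq v$ and $u \notin S^*$. So $u$ has a neighbor $y \in S^*$, and $y \neq x$ because $u \notin N[x]$.
The required path is $x,v,u,y$.

The graph $G[S^*]$ has a $2$-connected spanning subgraph with at most $2\,\opt$ edges.
Adding the above paths keeps it $2$-connected. So some $2$-connected subgraph with at most $2\,\opt+3|T|$ edges contains $T$.

If $|T|=1$, return a shortest cycle through $T$.
Otherwise, use the algorithm of Fleischer, Jain, and Williamson \cite{FJW}, which has ratio $2$ for min-cost network design with node-connectivity requirements in $\{0,1,2\}$.
With unit costs and requirement $2$ between all pairs in $T$, it returns at most $4\,\opt+6|T|$ edges.
Any two nodes of $T$ lie on a common cycle of this subgraph, so $T$ lies in one $2$-connected block.
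Return this block; it has no more nodes than edges.
\end{proof}

Applying Lemma~\ref{l:max} to a greedy dominating set of maximal nodes already gives ratio $O(\log\Delta)$.
To get the leading constant $1$, we apply it only to a small set, and attach the other nodes by two edges each.
For this we dominate most nodes many times, using a standard exponential potential.

Let $M \geq 2$ be an integer. For a multiset $D$ of nodes, $|D|$ counts multiplicities, and $d(u)$ is the total multiplicity of the nodes in $N[u]$.

\begin{lemma} \label{l:multi}
One can find in polynomial time a multiset $D$ and a set $T_0$, both consisting of maximal nodes, such that $T_0$ dominates all nodes $u$ with $d(u)<M$, and
$$
|T_0| \leq \opt, \qquad |D| \leq \frac{M}{M-1}\,(L+M\ln M)\,\opt+1 .
$$
\end{lemma}
\begin{proof}
Let $\Psi=\sum_{u \in V}M^{-d(u)}$. Start with $D=\empt$, so $\Psi=n$.
Repeatedly add to $D$ a copy of a maximal node that decreases $\Psi$ the most, until $\Psi \leq M^{-M}n/(\Delta+1)$.
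Since $S^*$ is dominating, some node $v$ satisfies $\sum_{u \in N[v]}M^{-d(u)} \geq \Psi/\opt$, and then so does some maximal node.
Hence each step multiplies $\Psi$ by at most $1-(1-1/M)/\opt$, which gives the bound on $|D|$.
At the end, at most $M^M\Psi \leq n/(\Delta+1) \leq \opt$ nodes have $d(u)<M$.
For each of them, put in $T_0$ a maximal node that dominates it.
\end{proof}

Take $M=1+\lceil\sqrt{L/\ln L}\,\rceil$; note that $L \geq \ln 3>1$. The algorithm is as follows.
\begin{enumerate}
\item
Compute $D$ and $T_0$. Let $T_1$ be the set of nodes with multiplicity at least $M/3$ in $D$.
\item
Start with $C=\empt$. Call a node of $D$ {\bf needy} if it is not in $T_1$ and has fewer than two neighbors in $C$.
While some $u \notin C$ has needy neighbors of total multiplicity at least $2M/3$, add $u$ to $C$.
\item
Each node of $C$ has two distinct neighbors in $D$, since needy nodes have multiplicity less than $M/3$.
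Let $T_2$ contain two such neighbors for each node of $C$, and let $T=T_0 \cup T_1 \cup T_2$.
\item
Apply Lemma~\ref{l:max} to $T$. Return the set $S$ that consists of the nodes of the resulting subgraph, the set $C$, and the nodes of $D$ that are not needy.
\end{enumerate}

We first check that $T$, $C$, and the non-needy nodes of $D$ together dominate $V$.
Let $u \notin C$ be a node that is not dominated by $T_0$, so $d(u) \geq M$.
After step 2, the needy nodes in $N[u]$ have total multiplicity less than $M/3+2M/3$. So $N[u]$ contains a non-needy node of $D$.
This also shows that $T \neq \empt$, as otherwise $C$ would be empty and all nodes of $D$ would be needy.

Each node of $C$ has two neighbors in $T$, and each non-needy node of $D$ is in $T$ or has two neighbors in $C$.
Hence $G[S]$ is $2$-connected.

In step 2, a node of $D$ gains at most two neighbors in $C$ while it is needy. So $|C| \cdot 2M/3 \leq 2|D|$.
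Thus $|C| \leq 3|D|/M$ and $|T_2| \leq 6|D|/M$, and clearly $|T_1| \leq 3|D|/M$. Therefore
$$
|S| \leq 4\,\opt+6|T|+|C|+|D| \leq 10\,\opt+(1+57/M)\,|D| .
$$
By Lemma~\ref{l:multi}, the ratio is $L+O(L/M+M\log M)=L+O(\sqrt{L\log L})$.

For the lower bound, take a {\sc Set Cover} instance. Form a complete graph on the sets, and join every element to the sets that contain it.
Any cover with at least three sets is a $2$-connected dominating set.
Conversely, a dominating set gives a cover of no larger size, by replacing each element in it by a set that contains this element.
It is NP-hard to approximate {\sc Set Cover} within $(1-\eps)\ln n$, where $n$ is the size of the instance \cite{DS}.
This completes the proof of Theorem~\ref{t:2}.

\section{Additional remarks} \label{s:rem}

Section~\ref{s:cds} applies also to {\sc $2$-Edge-Connected Dominating Set}.
In Lemma~\ref{l:max} one uses Jain's algorithm \cite{Jain} in place of \cite{FJW}, and returns the $2$-edge-connected component that contains $T$.
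This improves the ratio $O(\sigma\log n)$ of Belgi and Nutov \cite{BN} to $(1+o(1))\ln\Delta$.

Theorem~\ref{t:2} is unlikely to extend to node weights.
Given a {\sc Group Steiner Tree} instance, give its nodes weight $0$, and subdivide each edge by a node whose weight is the edge cost.
Add a node $z$ of weight $0$ adjacent to all these nodes. Then, for each group, add a node of prohibitive weight adjacent to its members.
If $S$ is a feasible solution without group nodes, then $S \sem \{z\}$ is connected and meets every group.
Conversely, a subdivided group Steiner tree with at least one edge, together with $z$, is a feasible solution.
So by \cite{HK}, node weighted {\TCDS} does not admit ratio $O(\log^{2-\eps}n)$, unless NP has quasi-polynomial Las Vegas algorithms.

We did not obtain a ratio below $1.5$ for {\TCA}, even for unit costs.
In particular, it remains open whether the unit cost ratio $1.393$ of \cite{CTZ} extends to all symmetric crossing families.

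\end{document}
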